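\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\DC}{\mathcal{DC}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\LV}{\mathsf{LV}}
\newcommand{\BM}{\mathsf{BM}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diam}{diam}

\title{Displacement convexity of generalized relative entropies\\ on branching spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

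\begin{abstract}
Ohta and Takatsu proved on weighted Riemannian manifolds that the displacement
convexity of one extremal entropy implies that of a whole class of generalized
relative entropies. We extend this to proper geodesic metric measure spaces,
with no non-branching assumption. The main step is to show that Sturm's and
Lott and Villani's curvature-dimension conditions $\CD(K,N)$ coincide for all
$K\in\R$ and $N\in[2,\infty]$, which answers a question of Rajala in this range.
The same holds for $N<0$ and $K\ge0$, and for $1<N<2$ and $K=0$.
For $N\in[2,\infty)$, both conditions are also equivalent to the reduced
condition $\CD^*(K,N)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This article takes up the main theorem of Ohta and Takatsu's work \cite{OT2}
on the $\varphi$-relative entropies $H_\varphi$. Such an entropy is the sum of
an internal energy generated by $\varphi$ and the potential energy of a
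function $\Psi$. The power function $\varphi(s)=s^{2-m}$ gives the
$m$-relative entropy $H_m$ of \cite{OT1}. On a weighted Riemannian manifold,
with $m=1-1/N$, \cite[Theorem~5.7]{OT2} says that the following are equivalent:
\begin{itemize}
\item $\mathrm{Ric}_N\ge0$ and $\mathrm{Hess}\,\Psi\ge K$.
\item $H_m$ is displacement $K$-convex.
\item Every admissible $H_\varphi$ whose growth exponent satisfies
$\theta_\varphi\le2-m$ is displacement $K$-convex.
\end{itemize}
The proof integrates an inequality for the Jacobian of the optimal transport map.

As is pointed out in \cite{OT2}, the last two conditions correspond to the two
definitions of the \emph{curvature-dimension condition} on metric measure spaces.
Sturm \cite{St1,St2} imposes a convexity inequality on the R\'enyi or Boltzmann
entropy. Lott and Villani \cite{LV1,LV2} impose it on all entropies in McCann's
class $\DC_N$ \cite{Mc}, along one and the same geodesic. The definitions agree
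on non-branching spaces \cite[Chapter~30]{Vi} and, more generally, on essentially
non-branching spaces. In the latter setting Cavalletti and Milman \cite{CM}
proved that they also agree with the \emph{reduced} condition $\CD^*(K,N)$ of
Bacher and Sturm \cite{BS}. Schultz \cite{Sc} showed that the `very strict'
strengthenings of the two definitions coincide.

All these results pass through a pointwise inequality for densities along an
optimal map. That route is closed in general, since there are $\CD(0,N)$ spaces
in which absolutely continuous measures are not joined by any optimal map
\cite{Ma}. Without a non-branching assumption, Rajala \cite{Ra1} constructed
geodesics with bounded densities from Sturm's condition, and asked whether
Sturm's condition implies Lott and Villani's (\cite[Section~1]{Ra1}).
To our knowledge this has remained open, even for $K=0$.
\medskip

Our first main theorem (Theorem~\ref{th:main}) gives an affirmative answer on
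every proper geodesic space, for all $K\in\R$ and $N\in[2,\infty]$, with the
sharp distortion coefficients. It also covers $N<0$ with $K\ge0$, and $1<N<2$
with $K=0$. We next show that $\CD^*(K,N)$ already suffices when
$N\in[2,\infty)$ (Theorem~\ref{th:red}). This removes the non-branching
assumption from the equivalence of $\CD^*(K,N)$ and $\CD(K,N)$ in \cite{CM}.
It cannot be removed from the local-to-global part of that work \cite{Ra2}.
Finally, we obtain the equivalence of Ohta and Takatsu on every proper geodesic
space, for every $N\in(-\infty,0)\cup[2,\infty)$ and every potential which is
$K$-convex along all geodesics (Theorem~\ref{th:ent}).
For $1<N<2$ and $K\ne0$ we get Lott and Villani's inequalities only at one
prescribed time (Remark~\ref{rm:small}). The case where $N$ and $K$ are both
negative is not treated.

The proof has two ingredients. The first turns a Brunn--Minkowski inequality
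into a transport with a sharp bound on the volume it occupies. We charge each
region a price equal to its congestion, and take an equilibrium in the spirit
of Wardrop's traffic model \cite{Wa}. The Brunn--Minkowski inequality then
shows that the most expensive region is not overloaded. This replaces the
redistribution of excess mass in \cite{Ra1}. The second ingredient makes the
construction iterable when $K\neq0$, by dividing out the volume distortion in
the direction of motion. Here we borrow from Cavalletti \cite{Ca} and
Cavalletti and Milman \cite{CM} the idea of transporting along the distance
from a level set of a Kantorovich potential, together with the third-order
estimate of \cite{CM}. We prove the forms we need, using neither needle
decompositions nor optimal maps.

The article is organized as follows. Section~\ref{sc:pre} fixes the
definitions, and Section~\ref{sc:pot} studies Kantorovich potentials.
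The two ingredients above occupy Sections~\ref{sc:flow} and~\ref{sc:BM}.
They are combined in Section~\ref{sc:main}, and Section~\ref{sc:ent} deals
with generalized relative entropies.

\section{Preliminaries}\label{sc:pre}

\subsection{Wasserstein geometry}

Throughout, $(X,d)$ is a proper geodesic metric space and $\omega$ is a Radon
measure with full support. Let $\Gamma(X)$ be the space of minimal geodesics
$\gamma:[0,1]\to X$, with speed $\ell(\gamma)=d(\gamma_0,\gamma_1)$ and
evaluation maps $\ev_t(\gamma)=\gamma_t$. For a finite measure $\Pi$ on
$\Gamma(X)$ we write $\Pi_t:=(\ev_t)_\sharp\Pi$. We call $\Pi$ an
\emph{optimal plan} if the law of $(\gamma_0,\gamma_1)$ is an optimal coupling
for the cost $d^2$. The minimal geodesics of the Wasserstein distance $W_2$ are
exactly the curves $(\Pi_t)$ given by optimal plans of mass one
\cite[Corollary~7.22]{Vi}.

The total variation norm is denoted by $\|\cdot\|$, and $\cP_b(X)$ is the set
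of probability measures with compact support and bounded density with respect
to $\omega$. Continuous surjections between compact metric spaces have Borel
sections, and we use this to select geodesics without further comment.

\subsection{Displacement convexity classes}

Let $N\in(-\infty,0)\cup(1,\infty]$ and $n:=N-1$, with $1/\infty=0$.
For $J>0$ set $g_N(J):=NJ^{1/N}$ and $g_\infty(J):=\log J$. These functions are
increasing and concave. The class $\DC_N$ consists of the continuous convex
functions $U:[0,\infty)\to\R$ with $U(0)=0$ such that
\[ f_U(J):=J\,U(1/J) \]
is a convex function of $g_N(J)$. This is \cite[Definition~3.1]{OT2}.
The function $f_U$ is non-increasing, hence also convex in $J$, and we put
$f_U(\infty):=U'(0)$. For a compactly supported finite measure with Lebesgue
decomposition $\mu=\rho\omega+\mu^s$, define
\[ U_\omega(\mu):=\int_XU(\rho)\,d\omega+U'(\infty)\mu^s[X]. \]
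This equals $\int f_U(1/\rho)\,d\mu$ if $\mu^s=0$. It is weakly lower
semi-continuous on the measures carried by a fixed compact set
\cite[Theorem~B.33]{LV2}. The choice $f_U=-g_N$ defines a strictly convex
$U_N\in\DC_N$, and we set $E_N:=(U_N)_\omega$. Thus $E_N$ is a multiple of the
R\'enyi entropy, and $E_\infty$ is the relative entropy.

For $p\in(0,1)$ consider the power means
$\sM^p_\alpha(u,v):=\{(1-p)u^\alpha+pv^\alpha\}^{1/\alpha}$, with
$\sM_0^p(u,v):=u^{1-p}v^p$. They are non-decreasing in $\alpha$, and concave in
$(u,v)$ if $\alpha\le1$. For $U\in\DC_N$ we have
\begin{equation}\label{eq:f}
f_U\big(\sM^p_{1/N}(u,v)\big)\le(1-p)f_U(u)+pf_U(v).
\end{equation}
H\"older's inequality gives, for $L>0$,
\begin{equation}\label{eq:Hol}
(1-p+pL)\,\sM^p_{1/n}(u,v/L)\ge\sM^p_{1/N}(u,v),
\end{equation}
with equality if $L=(v/u)^{1/N}$.

\subsection{Curvature-dimension conditions}

We always assume $K\ge0$ when $N<0$. For finite $N$, let $\bs_{K,N}$ solve
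$\bs''+(K/n)\bs=0$ with $\bs(0)=0$ and $\bs'(0)=1$. For $t\in(0,1)$ set
\[
\beta^t(r):=\bigg(\frac{\bs_{K,N}(tr)}{t\,\bs_{K,N}(r)}\bigg)^{N-1},\qquad
\beta_*^t(r):=\bigg(\frac{\bs_{K,N+1}(tr)}{t\,\bs_{K,N+1}(r)}\bigg)^{N},
\]
with value $1$ at $r=0$. We use $\beta_*$ only for $1<N<\infty$.
If $K>0$ and $1<N<\infty$, then $\beta^t(r):=\infty$ for $r\ge\pi\sqrt{n/K}$
and $\beta_*^t(r):=\infty$ for $r\ge\pi\sqrt{N/K}$. For $N=\infty$ put
$\beta^t(r):=e^{K(1-t^2)r^2/6}$. All these coefficients are non-decreasing in
$r$ if $K\ge0$, and non-increasing if $K\le0$.

Given $\mu_i=\rho_i\omega\in\cP_b(X)$ ($i=0,1$), a minimal geodesic $(\mu_t)$
between them and an optimal coupling $\pi$, consider the inequality
\begin{equation}\label{eq:CD}
U_\omega(\mu_t)\le\int\bigg\{(1-t)f_U\bigg(\frac{\beta^{1-t}(d(x,y))}{\rho_0(x)}\bigg)
+tf_U\bigg(\frac{\beta^{t}(d(x,y))}{\rho_1(y)}\bigg)\bigg\}\,d\pi(x,y).
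\end{equation}

\begin{definition}[Curvature-dimension conditions]
We say that $(X,d,\omega)$ satisfies
\begin{enumerate}[(1)]
\item $\CD(K,N)$ if any $\mu_0,\mu_1\in\cP_b(X)$ admit $(\mu_t)$ and $\pi$ such
that \eqref{eq:CD} holds for $U=U_N$ and all $t\in(0,1)$;
\item $\CD^*(K,N)$ if the same is true with $\beta_*$ in place of $\beta$;
\item $\LV(K,N)$ if any $\mu_0,\mu_1\in\cP_b(X)$ are joined by an optimal plan
$\Pi$ such that \eqref{eq:CD} holds for all $U\in\DC_N$ and all $t\in(0,1)$,
with $\mu_t=\Pi_t$ and $\pi=(\ev_0,\ev_1)_\sharp\Pi$.
\end{enumerate}
\end{definition}

The definitions in \cite{St1,St2,BS}, and in \cite{Oh} for $N<0$, involve more
measures and more exponents, so they imply (1) and (2), respectively.
For $N>1$, (3) is Lott and Villani's condition as given in
\cite[Definition~29.8]{Vi}. Indeed, it is enough to check that condition for
measures with continuous, compactly supported densities
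\cite[Corollary~29.23]{Vi}. Clearly (3) implies (1), and (1) implies (2) since
$\beta^t\ge\beta_*^t$ \cite{BS}.

If $K>0$ and $1<N<\infty$, then (1) gives $\diam X\le\pi\sqrt{n/K}$ and (2)
gives $\diam X\le\pi\sqrt{N/K}$. Otherwise the right hand side of
\eqref{eq:CD} would be $-\infty$ for measures on two small distant balls.

The curvature assumption will enter through the following two lemmas.

\begin{lemma}\label{lm:TV}
A geodesic given by $\CD(K,N)$ or $\CD^*(K,N)$ satisfies
$\|\mu_t-\mu_i\|\to0$ as $t\to i$, for $i=0,1$.
\end{lemma}

\begin{proof}
We use a midpoint argument as in \cite[Section~8]{OT2}, and treat $i=0$.
The coefficient $\beta^{1-t}$ is at least $1$ if $K\ge0$, and tends to $1$
uniformly on bounded sets otherwise. The second term in \eqref{eq:CD} is at
most $Ct$. Hence $\limsup_{t\downarrow0}E_N(\mu_t)\le E_N(\mu_0)$, and the same
holds with $\beta_*$. Let $\rho_t$ be the density of the absolutely continuous
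part of $\mu_t$. Lower semi-continuity along $(\mu_t+\mu_0)/2$ yields
\[ \int\bigg\{\frac{U_N(\rho_t)+U_N(\rho_0)}2-U_N\Big(\frac{\rho_t+\rho_0}2\Big)\bigg\}\,d\omega\to0. \]
By strict convexity, $\rho_t\to\rho_0$ in measure. Therefore
$\|\mu_t-\mu_0\|=2\int(\rho_0-\rho_t)_+\,d\omega\to0$.
\end{proof}

\begin{lemma}\label{lm:Jen}
Assume $\CD(K,N)$. Let $\mu',\mu''$ be compactly supported measures of equal
mass, with $u\mu'\le\omega$ and $v\mu''\le\omega$ for constants $u,v>0$.
Suppose that every optimal plan $\Pi$ between them has $\Pi_p$ concentrated on
a Borel set $Z$, and satisfies $\beta^{1-p}(\ell)\ge c_0$ and
$\beta^p(\ell)\ge c_1$ almost everywhere. Then
\[ \omega[Z]\ge\|\mu'\|\,\sM^p_{1/N}(c_0u,c_1v). \]
Under $\CD^*(K,N)$ the same holds with $\beta_*$.
\end{lemma}

\begin{proof}
By scaling we may assume $\|\mu'\|=1$. Jensen's inequality and \eqref{eq:CD} give
$-g_N(\omega[Z])\le E_N(\mu_p)\le-(1-p)g_N(c_0u)-pg_N(c_1v)$.
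\end{proof}

\section{Kantorovich potentials}\label{sc:pot}

This section uses no curvature assumption. Its estimates are versions of those
in \cite[Part~I]{CM}.

\subsection{Transport geodesics}

Fix $\mu_0,\mu_1\in\cP_b(X)$ with supports $X_0,X_1$. By Kantorovich duality
there are $\phi^-\in C(X_0)$ and $\phi^+\in C(X_1)$ such that
$\phi^+(y)-\phi^-(x)\le d(x,y)^2/2$, with equality on the support of every
optimal coupling. For $t\in(0,1]$ put
$\phi_t(z):=\min_{x\in X_0}\{\phi^-(x)+d(x,z)^2/(2t)\}$. Then $\phi_1\ge\phi^+$
on $X_1$, and
\begin{equation}\label{eq:HL}
\phi_s(z)=\min_{x\in X}\bigg\{\phi_t(x)+\frac{d(x,z)^2}{2(s-t)}\bigg\},\qquad0<t<s\le1.
\end{equation}
Given $0\le\ell_-\le\ell_+$, let $G=G[\ell_-,\ell_+]$ be the compact set of
geodesics $\gamma$ from $X_0$ to $X_1$ with
\[ \phi^+(\gamma_1)-\phi^-(\gamma_0)=\ell(\gamma)^2/2,\qquad\ell(\gamma)\in[\ell_-,\ell_+]. \]
Every finite measure on $G$ is an optimal plan. Along $\gamma\in G$ we have
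$\phi_t(\gamma_t)=\phi^-(\gamma_0)+t\ell(\gamma)^2/2$.

\begin{lemma}[Concatenation]\label{lm:cat}
Let $\gamma,\gamma'\in G$ and $0<r\le s<1$. Assume $\gamma_r=\gamma'_r$ if
$r=s$, and $\phi_s(\gamma'_s)-\phi_r(\gamma_r)=d(\gamma_r,\gamma'_s)^2/(2(s-r))$
if $r<s$. Then $\ell(\gamma)=\ell(\gamma')$. Moreover, the curve consisting of
$\gamma|_{[0,r]}$, any minimal geodesic from $\gamma_r$ to $\gamma'_s$, and
$\gamma'|_{[s,1]}$ belongs to $G$.
\end{lemma}

\begin{proof}
The energy $\frac12\int_0^1|\dot\eta|^2\,dt$ of this curve $\eta$ equals
$\phi^+(\gamma'_1)-\phi^-(\gamma_0)$, which is at most
$d(\gamma_0,\gamma'_1)^2/2$. Hence equality holds, and $\eta$ is minimal and of
constant speed.
\end{proof}

We record two consequences. First, for $t\in(0,1)$ the speed of $\gamma\in G$
is a function $\ell_t(\gamma_t)$ of its position. By compactness, $\ell_t(z)$
is continuous in $(t,z)$ on its domain. In particular, disjoint intervals of
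speeds give disjoint sets $\ev_t(G)$.

Second, let $\Pi$ be a measure on $G$ and $0<r<s<1$. The restriction of $\Pi$ to
$[r,s]$ gives equality in $\phi_s(y)-\phi_r(x)\le d(x,y)^2/(2(s-r))$, so every
optimal coupling of $\Pi_r$ and $\Pi_s$ does so. By gluing, we may therefore
replace $\Pi$ on $[r,s]$ with any optimal plan from $\Pi_r$ to $\Pi_s$. The result
is again a measure on $G$, with unchanged marginals outside $(r,s)$.
We call this \emph{surgery}.

\subsection{Distortion in the direction of motion}

From now on $\ell_->0$, unless otherwise stated. Fix a base time $b\in(0,1)$.
The \emph{level} of $\gamma\in G$ is $a(\gamma):=\phi_b(\gamma_b)$. Let $D_a$ be
the distance function from the set $\{\phi_b\le a\}$.

\begin{lemma}\label{lm:level}
Let $\gamma,\gamma'\in G$ have the same level $a$.
\begin{enumerate}[{\rm(i)}]
\item $D_a(\gamma_t)=(t-b)\ell(\gamma)$ for $t\in[b,1]$.
\item If $r,s\in(b,1)$ and $d(\gamma_r,\gamma'_s)=D_a(\gamma'_s)-D_a(\gamma_r)$,
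then $r\le s$ and the hypothesis of Lemma~$\ref{lm:cat}$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) follows from \eqref{eq:HL} and $\phi_t(\gamma_t)=a+(t-b)\ell(\gamma)^2/2$.
In (ii), the triangle inequality and (i) give
$d(\gamma_b,\gamma'_s)=(s-b)\ell(\gamma')$. Thus Lemma~\ref{lm:cat} applies at
the times $b$ and $s$, and $\ell(\gamma)=\ell(\gamma')=:\ell$. It follows that
$d(\gamma_r,\gamma'_s)=(s-r)\ell$ and
$\phi_s(\gamma'_s)-\phi_r(\gamma_r)=(s-r)\ell^2/2$.
\end{proof}

By \eqref{eq:HL}, the function
\[ t\longmapsto(t-b)\phi_t(z)=\min_{x\in X}\big\{(t-b)\phi_b(x)+d(x,z)^2/2\big\} \]
is concave on $(b,1)$. Let $a_t(z)$ be its right derivative. Put
$w_t(z):=-\partial_ta_t(z)\ge0$ where this derivative exists, and $w_t(z):=0$
elsewhere.

\begin{lemma}\label{lm:L}
Let $\gamma\in G$, $\ell=\ell(\gamma)$ and $b<t<s<1$.
\begin{enumerate}[{\rm(i)}]
\item We have $a_t(\gamma_t)=a(\gamma)$. For each $T<1$ there is $C$ such that
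$|a_\tau(z)-a_{\tau'}(z)|\le C|\tau-\tau'|$ whenever $\tau,\tau'\in(b,T]$ and
$z\in\ev_\tau(G)\cap\ev_{\tau'}(G)$.
\item If $\tau\mapsto a_\tau(\gamma_t)$ is differentiable at $t$, then
\[ L_t(\gamma):=\frac{\ell^2}{w_t(\gamma_t)}\in\bigg[\frac{1-t}{1-b},\frac tb\bigg]. \]
\item If in addition $\tau\mapsto a_\tau(\gamma_s)$ is differentiable at $s$, then
$L_t(\gamma)\ge1-p+pL_s(\gamma)$, where $p=(t-b)/(s-b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau\in(0,1)$ we have
\begin{equation}\label{eq:touch}
\phi^+(\gamma_1)-\frac{(1-t)^2\ell^2}{2(1-\tau)}\le\phi_\tau(\gamma_t)
\le\phi^-(\gamma_0)+\frac{t^2\ell^2}{2\tau},
\end{equation}
with equalities at $\tau=t$. Hence the derivative of $\phi_\tau(\gamma_t)$ at
$\tau=t$ is $-\ell^2/2$, and
$a_t(\gamma_t)=\phi_t(\gamma_t)-(t-b)\ell^2/2=a(\gamma)$.
The lower bound in \eqref{eq:touch} also shows that, for $z\in\ev_\tau(G)$ and
$\tau,\tau'\in(b,T]$,
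\[ (\tau'-b)\phi_{\tau'}(z)\ge(\tau-b)\phi_\tau(z)+a_\tau(z)(\tau'-\tau)-\tfrac C2(\tau'-\tau)^2. \]
Adding the same inequality with $\tau$ and $\tau'$ exchanged proves (i).

In (ii), $\tau\mapsto\phi_\tau(\gamma_t)$ has a second-order expansion at $t$.
Write its second derivative as $\ell^2h_t$. Then
$w_t(\gamma_t)=\ell^2\{1-(t-b)h_t\}$, and \eqref{eq:touch} gives
$-1/(1-t)\le h_t\le1/t$. This proves (ii).

For (iii), note that
\[ \phi_{s'}(\gamma_s)\le\phi_{t'}(\gamma_t)+\frac{(s-t)^2\ell^2}{2(s'-t')}, \]
with equality at $(t',s')=(t,s)$. Comparing second-order terms in a direction
$(\xi,\eta)$, we find $h_s\eta^2\le h_t\xi^2+(\eta-\xi)^2/(s-t)$.
Write $L_t=1+(t-b)\zeta$, so that $h_t=\zeta/L_t$ and $\zeta\ge-1/(1-b)$.
Choose $\xi=L_t$ and $\eta=1+(s-b)\zeta>0$. Then
$h_s\eta^2\le\zeta L_t+(s-t)\zeta^2=\zeta\eta$. Therefore
$1/L_s=1-(s-b)h_s\ge1/\eta$, which is (iii).
\end{proof}

We call $t\in(b,1)$ \emph{regular} if, for $\omega$-a.e.\ $z$, the function
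$\tau\mapsto a_\tau(z)$ is differentiable at $t$ and $t$ is a Lebesgue point of
$\tau\mapsto w_\tau(z)$. Almost every $t$ is regular by Fubini's theorem.
Hence almost every $T\in(b,1)$ is \emph{good}, meaning that $b+q(T-b)$ is regular
for all rational $q\in(0,1]$. These notions do not depend on $\ell_\pm$.
Set $w_b:=\ell_b^2$ on $\ev_b(G)$. For $t$ regular or equal to $b$, define
\[ \omega_t:=w_t\,\omega|_{\ev_t(G)}. \]
By Lemma~\ref{lm:L}(ii), $w_t$ lies between two positive constants
$\omega$-a.e.\ on $\ev_t(G)$.

\section{From the Brunn--Minkowski inequality to transports}\label{sc:flow}

In this section we fix $0<r<t<s<1$ and finite measures $\nu_r,\nu_t,\nu_s$ on $X$.
We also fix a smooth, concave, $1$-homogeneous function
$M:(0,\infty)^2\to(0,\infty)$ which is increasing in each variable.
For Borel sets $A,B\subset X$ put
\[ G(A,B):=\{\gamma\in G\,|\,\gamma_r\in A,\ \gamma_s\in B\},\qquad Z(A,B):=\ev_t\big(G(A,B)\big). \]
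The set $Z(A,B)$ is analytic, hence measurable. Lemma~\ref{lm:cat} gives the
exchange property
\begin{equation}\label{eq:ex}
Z(A,B)\cap Z(A',B')\ne\emptyset\quad\Longrightarrow\quad
G(A,B')\ne\emptyset\ \text{ and }\ G(A',B)\ne\emptyset.
\end{equation}

\begin{definition}
We say that $\BM(M)$ holds if
\[ \nu_t[Z(A,B)]\ge M(u,v)\|\Pi\| \]
for all compact sets $A,B$, all constants $u,v>0$ and all measures $\Pi$ on $G$
with $u\Pi_r\le\nu_r|_A$ and $v\Pi_s\le\nu_s|_B$.
\end{definition}

By inner regularity, the inequality then holds for Borel sets $A,B$ as well.
We first allow $u$ and $v$ to vary. The decomposition in the proof is modelled on
the principal partition of a polymatroid \cite{Fu}. We shall use Strassen's
theorem \cite{Str} in the following form. Let $\alpha,\alpha'$ be finite measures
and $R$ be a closed relation on a compact metric space, and suppose
$\alpha[S]\le\alpha'[R(S)]$ for all compact $S$. Then some measure on $R$ has
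first marginal $\alpha$ and second marginal at most $\alpha'$.

\begin{lemma}\label{lm:var}
Assume $\BM(M)$. Let $A,B$ be Borel sets, $u,v:X\to[c,C]\subset(0,\infty)$ be
Borel functions, and $\Pi$ be a measure on $G$ with $u\Pi_r\le\nu_r|_A$ and
$v\Pi_s\le\nu_s|_B$. Then
\[ \nu_t[Z(A,B)]\ge\int M\big(u(\gamma_r),v(\gamma_s)\big)\,d\Pi(\gamma). \]
\end{lemma}

\begin{proof}
Put $\alpha:=\nu_r|_A$, $\alpha':=\nu_s|_B$ and $R(S):=\ev_s(G(S,X))$.
Fix $q>1$ and $\lambda_0>0$. Set $\lambda_j:=q^j\lambda_0$, and take $k$ with
$\lambda_k\ge C/c$. We construct successively disjoint $\sigma$-compact sets
$A_0,\dots,A_k\subset A$ such that, with
$B_j:=R(A_j)\setminus\bigcup_{i<j}B_i$,
\begin{equation}\label{eq:Hall}
\alpha'[B_j]\le\lambda_j\alpha[A_j],\qquad
\alpha'\Big[R(S)\setminus\bigcup_{i\le j}B_i\Big]\ge\lambda_j\alpha[S]
\end{equation}
for all compact $S\subset A\setminus\bigcup_{i\le j}A_i$.

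To obtain $A_j$, call a compact subset $S$ of the unused part of $A$ eligible if
the part of $R(S)$ not yet covered has $\alpha'$-measure less than
$\lambda_j\alpha[S]$. As long as possible, add to $A_j$ an eligible set whose
$\alpha$-measure is at least half the supremum over eligible sets, and regard its
image under $R$ as covered. The first inequality in \eqref{eq:Hall} follows by
summation. If the process stops, the second is immediate. If not, the measures
of the added sets tend to zero. A set violating the second inequality would have
positive measure and be eligible at all late stages, which is impossible.

Let $A_{k+1}$ be the rest of $A$ and $B_{k+1}$ be the rest of $X$. Then
$G(A_i,B_j)\ne\emptyset$ implies $j\le i$. By \eqref{eq:ex}, the sets
$Z(A_j,B_j)$ are disjoint. For $1\le j\le k+1$, \eqref{eq:Hall} at the index $j-1$
and Strassen's theorem provide a measure $\Pi^j$ on $G$ with
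$\Pi^j_r=\alpha|_{A_j}$ and $\lambda_{j-1}\Pi^j_s\le\alpha'|_{B_j}$.
Hence $\BM(M)$ yields
\begin{equation}\label{eq:sum}
\nu_t[Z(A,B)]\ge\sum_{j=1}^{k+1}M(1,\lambda_{j-1})\alpha[A_j].
\end{equation}

We now estimate $\int M(u,v)\,d\Pi$. The geodesics with $\gamma_s\in B_0$
contribute at most $M(C/c,1)\lambda_0\|\alpha\|$. Those with
$\gamma_r\in A_{k+1}$ contribute at most $M(1,\lambda_k)\alpha[A_{k+1}]$.
Almost every other geodesic lies in $G(A_i,B_j)$ with $1\le j\le i\le k$.
Put $(P_i,Q_i):=\nabla M(1,\lambda_{i-1})$. By concavity and homogeneity,
$Q_i$ is non-increasing in $i$, and
\[ M(u,v)\le P_iu+Q_iv\le P_iu+Q_jv. \]
These geodesics therefore contribute at most
\[ \sum_{j=1}^k\big(P_j\alpha[A_j]+Q_j\alpha'[B_j]\big)
\le\sum_{j=1}^k(P_j+Q_j\lambda_j)\alpha[A_j]
\le q\sum_{j=1}^kM(1,\lambda_{j-1})\alpha[A_j]. \]
Compare with \eqref{eq:sum}, and let $\lambda_0\downarrow0$ and $q\downarrow1$.
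\end{proof}

The next proposition is our substitute for the Jacobian inequality.

\begin{proposition}[Volume bound]\label{pr:flow}
Assume $\BM(M)$. Let $u,v:X\to[c,C]\subset(0,\infty)$ be Borel functions and
$\Pi$ be a measure on $G$ with $u\Pi_r\le\nu_r$ and $v\Pi_s\le\nu_s$.
Put $V(\gamma):=M(u(\gamma_r),v(\gamma_s))$. Then there is a measure $\Pi'$ on
$G$ such that
\[ \Pi'_r=\Pi_r,\qquad\Pi'_s=\Pi_s,\qquad(\ev_t)_\sharp(V\Pi')\le\nu_t. \]
\end{proposition}

\begin{proof}
Partition $\ev_t(G)$ into finitely many Borel sets $C_i$ ($i\in I$) of diameter
at most $\delta$, and put $c_i:=\nu_t[C_i]+\delta/\#I$. Consider the compact set
of labelled geodesics
\[ \widetilde G:=\{(\gamma,i)\in G\times I\,|\,\gamma_t\in\overline{C_i}\}. \]
Let $\cK$ be the set of measures on $\widetilde G$ under which $\gamma_r$ and
$\gamma_s$ have the laws $\Pi_r$ and $\Pi_s$. It is nonempty, convex and weakly
compact. Define the congestion of the $i$-th cell by
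\[ \kappa_i(\Lambda):=\frac1{c_i}\int_{G\times\{i\}}V\,d\Lambda,\qquad\Lambda\in\cK. \]
The map $\kappa=(\kappa_i)$ is affine and takes values in some cube $[0,H]^I$.
It is continuous by Lusin's theorem, because the two marginals are fixed.
For $h\in[0,H]^I$, let $\cK_h$ be the set of minimizers in $\cK$ of
$\int h_i\,d\Lambda(\gamma,i)$. The correspondence $h\mapsto\kappa(\cK_h)$ has
closed graph and nonempty convex values. Kakutani's fixed point theorem gives
$h$ and $\Lambda\in\cK_h$ with $\kappa(\Lambda)=h$.

We claim that $h^*:=\max_ih_i\le1$. Put $I^*:=\{i\,|\,h_i=h^*\}$, and let
$\Lambda^*$ be the restriction of $\Lambda$ to the labels in $I^*$.
Choose $g>0$ with $h_i\le h^*-g$ for $i\notin I^*$. Given $\eta>0$, Kantorovich
duality (the minimax theorem for measures on $\widetilde G$) provides continuous
functions $\xi,\zeta$ such that
\begin{equation}\label{eq:dual}
\xi(\gamma_r)+\zeta(\gamma_s)\le h_i\ \text{ on }\widetilde G,\qquad
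\int\{h_i-\xi(\gamma_r)-\zeta(\gamma_s)\}\,d\Lambda\le\eta.
\end{equation}
For $y\in[0,g)$ and $j\in\mathbb Z$, set $I_j:=[y+jg,y+(j+1)g)$ and
\[ A_j:=\{\xi\in I_j\},\qquad B_j:=\{h^*-\zeta\in I_j\}. \]
These sets have three properties.
\begin{itemize}
\item On $G(A_j,B_j)$ we have $\xi(\gamma_r)+\zeta(\gamma_s)>h^*-g$.
By \eqref{eq:dual}, this forces $Z(A_j,B_j)\subset\bigcup_{i\in I^*}C_i$.
\item If $j>j'$, then a geodesic in $G(A_j,B_{j'})$ would satisfy
$\xi(\gamma_r)+\zeta(\gamma_s)>h^*$, contrary to \eqref{eq:dual}.
By \eqref{eq:ex}, the sets $Z(A_j,B_j)$ are disjoint.
\item Two numbers at distance $e$ lie in different intervals $I_j$ for a
proportion at most $e/g$ of the values of $y$. By \eqref{eq:dual}, we can choose
$y$ so that $\Lambda^*$ has mass at most $\eta/g$ outside $\bigcup_jG(A_j,B_j)$.
\end{itemize}
Applying Lemma~\ref{lm:var} to the part of $\Lambda^*$ on each $G(A_j,B_j)$, we get
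\[ \sum_{i\in I^*}c_i\ge\sum_j\nu_t[Z(A_j,B_j)]
\ge\int V\,d\Lambda^*-\frac\eta g\sup V
=h^*\sum_{i\in I^*}c_i-\frac\eta g\sup V. \]
Letting $\eta\downarrow0$ proves the claim.

Let $\Pi^\delta$ be the projection of $\Lambda$ to $G$. For every continuous
$\chi\ge0$, the claim gives
$\int\chi(\gamma_t)V\,d\Pi^\delta\le\sum_ic_i\sup_{C_i}\chi$.
By Lusin's theorem again, any weak limit point of $\Pi^\delta$ as
$\delta\downarrow0$ has the required properties.
\end{proof}

\section{A Brunn--Minkowski inequality with exponent $N-1$}\label{sc:BM}

In this section $N\in(-\infty,0)\cup[2,\infty]$, so that $1/n\le1$.
Put $\theta:=\ell_-$ if $K\ge0$ and $\theta:=\ell_+$ if $K<0$.
For $r<t<s$ and $p=(t-r)/(s-r)$, define
\[ M_{r,t,s}(u,v):=\sM^p_{1/n}\Big(\beta^{1-p}\big((s-r)\theta\big)u,\ \beta^p\big((s-r)\theta\big)v\Big). \]
This function is as in Section~\ref{sc:flow}. For finite $N$,
\begin{equation}\label{eq:ODE}
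M_{r,t,s}(u,v)^{1/n}=\frac{\bs_{K,N}((s-t)\theta)u^{1/n}+\bs_{K,N}((t-r)\theta)v^{1/n}}{\bs_{K,N}((s-r)\theta)}
\end{equation}
is the solution in $t$ of $y''+(K\theta^2/n)y=0$ with boundary values $u^{1/n}$
and $v^{1/n}$. For $N=\infty$, $\log M_{r,t,s}(u,v)$ solves $y''=-K\theta^2$ with
boundary values $\log u$ and $\log v$. Define $M^*_{r,t,s}$ in the same way as
$M_{r,t,s}$, with $\beta_*$ in place of $\beta$.

\begin{proposition}\label{pr:BM}
Let $b\le r<t<s<1$, where $t,s$ are regular and $r$ is regular or equal to $b$.
Then $\CD(K,N)$ implies $\BM(M_{r,t,s})$ for the measures
$\omega_r,\omega_t,\omega_s$. Likewise, $\CD^*(K,N)$ implies $\BM(M^*_{r,t,s})$.
\end{proposition}

\begin{proof}
The two proofs are identical, and we give the first. Take compact sets $A,B$,
constants $u,v$ and $\Pi\neq0$ with $u\Pi_r\le\omega_r|_A$ and
$v\Pi_s\le\omega_s|_B$. By surgery and Lemma~\ref{lm:TV}, we may assume that
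$\Pi_\tau\to\Pi_r$ as $\tau\downarrow r$ and $\Pi_\tau\to\Pi_s$ as
$\tau\uparrow s$, in total variation. Fix $\lambda>0$ and let $\ve>0$ be small.
We shall thicken the two ends of the transport in time, by about $\ve$ and
$\lambda\ve$, and apply the curvature condition at each level separately.

\emph{Step 1: Thickening.}
On $[r,r+\ve]\times X$ consider the measures
\[ \Sigma:=d\Pi_\tau\,d\tau,\qquad\Sigma':=u^{-1}w_\tau\,d\omega\,d\tau. \]
Since $\Pi_\tau$ is carried by $\ev_\tau(G)$, we have
\[ \|(\Sigma-\Sigma')_+\|\le\int_r^{r+\ve}\bigg\{\|\Pi_\tau-\Pi_r\|
+\frac1u\int_{\ev_r(G)\cap\ev_\tau(G)}(w_r-w_\tau)_+\,d\omega\bigg\}\,d\tau=o(\ve). \]
For regular $r$, the last equality follows from the Lebesgue point property and
dominated convergence. For $r=b$, it follows from the bound
$w_\tau\ge(b/\tau)\ell_\tau^2$ in Lemma~\ref{lm:L}(ii) and the continuity of
$\ell_\tau(z)$. Let $\chi_0\in[0,1]$ be the density of $\min\{\Sigma,\Sigma'\}$
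with respect to $\Sigma$. Then $\chi_0\Sigma\le\Sigma'$ and
$\int(1-\chi_0)\,d\Sigma=o(\ve)$. Define $\chi_1$ in the same way on
$[s-\lambda\ve-\ve^2,s]\times X$, with $v$ in place of $u$. It has the analogous
properties.

Put $l_i:=(1+\ve^2)^i\ell_-$, and let $G_i$ be the set of $\gamma\in G(A,B)$ with
$\ell(\gamma)\in[l_i,l_{i+1})$. For $\gamma\in G_i$ and $\sigma\in[\ve^2,\ve]$, set
\[ \tau_0:=b+\frac{l_i}{\ell(\gamma)}(r-b+\sigma),\qquad
\tau_1:=b+\frac{l_i}{\ell(\gamma)}(s-b-\lambda\ve+\lambda\sigma). \]
Then $\tau_0\in[r,r+\ve]$ and $\tau_1\in[s-\lambda\ve-\ve^2,s]$. Define
\[ dQ(\gamma,\sigma):=\ve^{-1}\chi_0(\tau_0,\gamma_{\tau_0})\chi_1(\tau_1,\gamma_{\tau_1})\,d\Pi(\gamma)\,d\sigma. \]
Changing variables from $\sigma$ to $\tau_0$ and to $\tau_1$ shows that
$\|Q\|\to\|\Pi\|$ as $\ve\downarrow0$. It also shows that the law of
$(\tau_0,\gamma_{\tau_0})$ under $Q$ is at most $(1+\ve^2)\ve^{-1}\Sigma'$.

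For fixed $z$, the monotone map $\tau\mapsto a_\tau(z)$ pushes
$w_\tau(z)\,d\tau$ forward to a measure not exceeding the Lebesgue measure $da$.
Moreover, $a(\gamma)=a_{\tau_0}(\gamma_{\tau_0})$ by Lemma~\ref{lm:L}(i).
The same applies at $\tau_1$. Hence the laws of $(a(\gamma),\gamma_{\tau_0})$ and
$(a(\gamma),\gamma_{\tau_1})$ under $Q$ are at most $u_\ve^{-1}\,da\,d\omega$ and
$v_\ve^{-1}\,da\,d\omega$, respectively, where
\[ u_\ve:=\frac{\ve u}{1+\ve^2},\qquad v_\ve:=\frac{\lambda\ve v}{1+\ve^2}. \]

\emph{Step 2: Transport at a fixed level.}
Disintegrate the part of $Q$ over $G_i$ with respect to the level, as
$\int Q_{i,a}\,da$. For a.e.\ $a$, the laws $\mu',\mu''$ of
$\gamma_{\tau_0},\gamma_{\tau_1}$ under $Q_{i,a}$ satisfy $u_\ve\mu'\le\omega$ and
$v_\ve\mu''\le\omega$. By Lemma~\ref{lm:level}(i), the pair
$(x,y)=(\gamma_{\tau_0},\gamma_{\tau_1})$ satisfies
\begin{equation}\label{eq:par}
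\begin{gathered}
D_a(x)=l_i(r-b+\sigma),\qquad D_a(y)=l_i(s-b-\lambda\ve+\lambda\sigma),\\
d(x,y)=D_a(y)-D_a(x).
\end{gathered}
\end{equation}
The function $D_a$ is $1$-Lipschitz, and the monotone coupling is the unique
optimal coupling on $\R$. Thus our coupling of $\mu'$ and $\mu''$ is optimal, and
\emph{every} optimal coupling is concentrated on pairs satisfying \eqref{eq:par}
for some $\sigma\in[\ve^2,\ve]$.

For almost every such pair, $x=\gamma_\tau$ and $y=\gamma'_{\tau'}$ for some
$\gamma,\gamma'\in G_i$ of level $a$ and some $\tau,\tau'\in[r,s]$.
By Lemmas~\ref{lm:level}(ii) and~\ref{lm:cat}, any minimal geodesic from $x$ to $y$
is a piece of an element of $G_i$ of level $a$. At its $p$-intermediate point,
$D_a$ equals $l_i\{t-b-p\lambda\ve+(1-p+p\lambda)\sigma\}$. That point is
therefore reached at a time in
\[ I_\ve:=[t-p\lambda\ve-\ve^2,\ t+(1-p)\ve]. \]
Consider the $\sigma$-compact set
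$F_i:=\{(a(\gamma),\gamma_\tau)\,|\,\gamma\in G_i,\ \tau\in I_\ve\}\subset\R\times X$
and its sections $F_{i,a}\subset X$. We have $d(x,y)=l_i(s-r)+O(\ve)$.
Writing $c_0:=\beta^{1-p}((s-r)\theta)$ and $c_1:=\beta^p((s-r)\theta)$,
we deduce from Lemma~\ref{lm:Jen} that
\begin{equation}\label{eq:slab}
\omega[F_{i,a}]\ge\big(1-o(1)\big)\|Q_{i,a}\|\,\sM^p_{1/N}(c_0u_\ve,c_1v_\ve),
\end{equation}
where $o(1)$ is uniform in $i$ and $a$.

\emph{Step 3: Integration over the levels.}
The sets $F_i$ are disjoint. Indeed, two geodesics of the same level through a
common point have the same speed, by Lemmas~\ref{lm:level}(ii) and~\ref{lm:cat}.
With $F:=\bigcup_iF_i$, \eqref{eq:slab} therefore gives
\[ \liminf_{\ve\downarrow0}\ve^{-1}(da\otimes\omega)[F]\ge\|\Pi\|\,\sM^p_{1/N}(c_0u,\lambda c_1v). \]
On the other hand, the section of $F$ at $z\in X$ is empty unless $z$ is within
$O(\ve)$ of the compact set $Z(A,B)$. By Lemma~\ref{lm:L}(i), its length is at most
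\[ \min\big\{C|I_\ve|,\ a_{\min I_\ve}(z)-a_{\max I_\ve}(z)\big\}. \]
Since $t$ is regular, dominated convergence yields
\[ \limsup_{\ve\downarrow0}\ve^{-1}(da\otimes\omega)[F]\le(1-p+p\lambda)\int_{Z(A,B)}w_t\,d\omega. \]
Finally, choose $\lambda=(c_1v/(c_0u))^{1/n}$. The equality case of
\eqref{eq:Hol} gives
$\omega_t[Z(A,B)]\ge\|\Pi\|\,\sM^p_{1/n}(c_0u,c_1v)$, as required.
\end{proof}

\section{Equivalence of the curvature-dimension conditions}\label{sc:main}

\subsection{Sturm's and Lott and Villani's conditions}

\begin{theorem}[Equivalence of the two definitions]\label{th:main}
Let $(X,d)$ be a proper geodesic space and $\omega$ be a Radon measure with full
support. Suppose that $N\in[2,\infty]$ and $K\in\R$, or $N<0$ and $K\ge0$, or
$1<N<2$ and $K=0$. Then $\CD(K,N)$ is equivalent to $\LV(K,N)$.
\end{theorem}

Assume $\CD(K,N)$. We first construct a transport which is good at finitely many
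times. It is built backwards, always keeping the base time $b$ as the left endpoint.

\begin{proposition}\label{pr:grid}
Let $T$ be good and $t_j:=b+j(T-b)/k$ for $0\le j\le k$, where $k\ge2$.
Let $J_0,J_1:X\to[c,C]\subset(0,\infty)$ be Borel functions and $\Pi$ be a measure
on $G$ with $J_0\Pi_b\le\omega$ and $J_1\Pi_T\le\omega$. Then there is a measure
$\Pi'$ on $G$ with $\Pi'_b=\Pi_b$ and $\Pi'_T=\Pi_T$ such that
\begin{equation}\label{eq:grid}
U_\omega(\Pi'_{t_j})\le\int\Big\{(1-p)f_U\big(\beta^{1-p}J_0(\gamma_b)\big)
+pf_U\big(\beta^pJ_1(\gamma_T)\big)\Big\}\,d\Pi
\end{equation}
for all $U\in\DC_N$ and $0<j<k$. Here $p=j/k$, and the coefficients are evaluated
at $(T-b)\theta$.
\end{proposition}

\begin{proof}
Suppose first $N\notin(1,2)$, and let $\Pi\ne0$. Put $u:=w_bJ_0$, $v_k:=w_TJ_1$,
$\Pi^k:=\Pi$ and $M_j:=M_{b,t_j,t_{j+1}}$. Then $u\Pi_b\le\omega_b$ and
$v_k\Pi_T\le\omega_T$. For $j=k-1,\dots,1$, Propositions~\ref{pr:BM}
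and~\ref{pr:flow} give a measure $\Pi^j$ on $G$ with $\Pi^j_b=\Pi_b$ and
$\Pi^j_{t_{j+1}}=\Pi^{j+1}_{t_{j+1}}$ such that
\begin{equation}\label{eq:vj}
v_j\Pi^j_{t_j}\le\omega_{t_j}.
\end{equation}
Here $v_j(z)$ is the conditional mean of
$M_j(u(\gamma_b),v_{j+1}(\gamma_{t_{j+1}}))$ under $\Pi^j$, given $\gamma_{t_j}=z$.
Each $v_j$ lies between two positive constants, so the induction can proceed.

We now form a Markov chain, using the symbol $\E$ for integration against its
law, which has total mass $\|\Pi\|$. Let $z_1$ have the law $\Pi^1_{t_1}$.
Given $z_j$, sample a geodesic from $\Pi^j$ conditioned on $\gamma_{t_j}=z_j$,
independently of the past, and put $x_j:=\gamma_b$ and $z_{j+1}:=\gamma_{t_{j+1}}$.
Then $z_j$ has the law $\Pi^j_{t_j}$, and every $x_j$ has the law $\Pi_b$.
By Lemma~\ref{lm:cat}, all the sampled geodesics have a common speed $\ell$.
Their pieces concatenate to a geodesic $\gamma\in G$ which passes through
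$x_1,z_1,\dots,z_k$ at the times $t_0,\dots,t_k$. Let $\Pi'$ be its law.

Define $W_k:=v_k(z_k)$ and $W_j:=M_j(u(x_j),W_{j+1})$. The concavity and
monotonicity of $M_j$, together with the Markov property, give inductively
\begin{equation}\label{eq:cond}
\E[W_j\,|\,z_j]\le v_j(z_j).
\end{equation}
Note that $u(x_i)=\ell^2J_0(x_i)$ and $W_k=\ell^2J_1(z_k)/L_T(\gamma)$.
By \eqref{eq:ODE}, $W_j^{1/n}$ is a linear combination of $W_k^{1/n}$ and the
$u(x_i)^{1/n}$, $j\le i<k$, with positive deterministic coefficients. When all the
$u(x_i)$ have the same value $u$, uniqueness for the boundary value problem gives
$W_j=M_{b,t_j,T}(u,W_k)$. Consequently, in general,
\[ W_j=\ell^2\,\sM^p_{1/n}\big(\beta^{1-p}\bar J,\ \beta^pJ_1(z_k)/L_T(\gamma)\big), \]
where $\bar J$ is a power mean of order $1/n$ of the $J_0(x_i)$, $j\le i<k$, with
deterministic weights. For $N=\infty$ the same argument applies to the logarithms.
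Lemma~\ref{lm:L}(iii) and \eqref{eq:Hol} now imply, almost surely,
\begin{equation}\label{eq:key}
\frac{W_j}{w_{t_j}(z_j)}=\frac{L_{t_j}(\gamma)W_j}{\ell^2}
\ge\sM^p_{1/N}\big(\beta^{1-p}\bar J,\ \beta^pJ_1(z_k)\big).
\end{equation}

By \eqref{eq:vj}, the density of $\Pi'_{t_j}$ is at most $w_{t_j}/v_j$.
As $f_U$ is convex and non-increasing, \eqref{eq:cond}, \eqref{eq:key} and
\eqref{eq:f} yield
\[ U_\omega(\Pi'_{t_j})\le\E f_U\bigg(\frac{v_j(z_j)}{w_{t_j}(z_j)}\bigg)
\le\E f_U\bigg(\frac{W_j}{w_{t_j}(z_j)}\bigg)
\le(1-p)\E f_U(\beta^{1-p}\bar J)+p\,\E f_U\big(\beta^pJ_1(z_k)\big). \]
Since $1/n\ge1/N$, $\bar J$ is at least the power mean of order $1/N$ with the same
weights. Thus $f_U(\beta^{1-p}\bar J)$ is at most the weighted average of the
$f_U(\beta^{1-p}J_0(x_i))$. Each $x_i$ has the law $\Pi_b$, so \eqref{eq:grid} follows.

If $1<N<2$ and $K=0$, use the measures $\omega|_{\ev_t(G)}$ and the means
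$\sM^p_{1/N}$ instead. The condition $\BM$ for them follows directly from
Lemma~\ref{lm:Jen} and surgery. The argument above then applies with $n$ replaced
by $N$, and with $w$, $L$ and $\ell^2$ replaced by $1$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
Let $\mu_i=\rho_i\omega\in\cP_b(X)$ with $\rho_i\le C_0$. Let $\Pi^\circ$ be an
optimal plan representing the geodesic given by $\CD(K,N)$. For each large $k$,
choose a base time $b_k<1/k$ and a good time $T_k>1-1/k$. Choose also finitely
many disjoint compact intervals in $(0,\infty)$, of length at most $1/k$, such that
the set of geodesics whose speed is neither zero nor in one of them has
$\Pi^\circ$-measure at most $1/k$.

Let $\rho_0^k,\rho_1^k$ be the densities of the absolutely continuous parts of
$\Pi^\circ_{b_k},\Pi^\circ_{T_k}$. Let $\Omega_k$ be the set of geodesics such that
\begin{itemize}
\item the speed is zero or lies in one of the chosen intervals;
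\item $\gamma_{b_k}$ and $\gamma_{T_k}$ avoid fixed $\omega$-null sets carrying the
singular parts;
\item $\rho_0^k(\gamma_{b_k})\le2C_0$ and $\rho_1^k(\gamma_{T_k})\le2C_0$.
\end{itemize}
Let $J_i^k$ be $1/\rho_i^k$ truncated to $[1/(2C_0),k]$.
By Lemma~\ref{lm:TV} we have $\Pi^\circ[\Omega_k]\to1$. The same lemma and Lusin's
theorem show that, in $\Pi^\circ$-probability,
\begin{equation}\label{eq:prob}
J_0^k(\gamma_{b_k})\to1/\rho_0(\gamma_0),\qquad J_1^k(\gamma_{T_k})\to1/\rho_1(\gamma_1).
\end{equation}

Apply Proposition~\ref{pr:grid} to the part of $\Pi^\circ|_{\Omega_k}$ belonging to
each interval of speeds. Leave the part of speed zero unchanged. It satisfies
\eqref{eq:grid} with $\theta=0$, since its density is at most
$\min\{1/J_0^k,1/J_1^k\}$. Let $\Pi^{(k)}$ be the sum of the resulting measures.
Their marginals at an interior time are mutually singular, so $U_\omega$ is
additive over them. Thus $\Pi^{(k)}$ satisfies \eqref{eq:grid}, where the integral
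is taken against $\Pi^\circ|_{\Omega_k}$ and $\theta$ is a function of $\gamma$ with
$|\theta-\ell(\gamma)|\le1/k$.

A subsequence of $\Pi^{(k)}$ converges weakly to an optimal plan $\Pi$.
The speed is a function of the position at interior times, so the laws of
$(\gamma_{b_k},\ell)$ and of $(\gamma_{T_k},\ell)$ are the same under $\Pi^{(k)}$ as
under $\Pi^\circ|_{\Omega_k}$. Hence the laws of $(\gamma_0,\ell)$ and of
$(\gamma_1,\ell)$ are the same under $\Pi$ as under $\Pi^\circ$. In particular,
$\Pi$ joins $\mu_0$ to $\mu_1$, and the right hand side of \eqref{eq:CD} takes the
same value for the two plans.

Given $t\in(0,1)$ and $U\in\DC_N$, choose grid times converging to $t$.
On the left of \eqref{eq:grid} we use lower semi-continuity. On the right, the
integrands are uniformly bounded above, because $J_i^k\ge1/(2C_0)$ and the
coefficients are bounded away from zero. By \eqref{eq:prob} they converge in
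probability, in $[-\infty,\infty)$, to the integrand of \eqref{eq:CD}.
Fatou's lemma gives \eqref{eq:CD} for $\Pi$, which depends on neither $t$ nor $U$.
\end{proof}

\begin{remark}\label{rm:small}
For $1<N<2$ the mean $\sM^p_{1/n}$ is not concave, and this is why $K\ne0$ is
excluded there. One may still apply Proposition~\ref{pr:flow} once, at a prescribed
time $t$, with the measures $\omega|_{\ev_\tau(G)}$ and the function
$\sM^p_{1/N}(\beta^{1-p}u,\beta^pv)$. The limiting argument above then gives
\eqref{eq:CD} for all $U\in\DC_N$ at that time. We do not know whether the plan can
be chosen independently of $t$ in this case.
\end{remark}

\subsection{The reduced condition}

\begin{theorem}[Self-improvement of the reduced condition]\label{th:red}
Let $(X,d,\omega)$ be as in Theorem~$\ref{th:main}$, $K\in\R$ and $N\in[2,\infty)$.
Then $\CD^*(K,N)$, $\CD(K,N)$ and $\LV(K,N)$ are mutually equivalent.
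\end{theorem}

\begin{proof}
Assume $\CD^*(K,N)$. The proof of Theorem~\ref{th:main} needs only
Lemma~\ref{lm:TV}, the bound $\diam X\le\pi\sqrt{n/K}$ for $K>0$, and
$\BM(M_{b,t,s})$ for times $t<s$ of the form $b+q(T-b)$ with $q$ rational and $T$
good. We obtain the last two by subdividing time, as in \cite{BS}.

Take $\Pi\ne0$ on $G$ with $u\Pi_b\le\omega_b|_A$ and $v\Pi_s\le\omega_s|_B$.
Let $b=r_0<\dots<r_k=s$ be a uniform grid of step $\Delta$ containing $t$.
All the times $r_1,\dots,r_k$ are regular. Call $(y_0,\dots,y_k)\in[0,\infty)^{k+1}$
\emph{attainable} if $y_0=u^{1/n}$, $y_k=v^{1/n}$, and some measure $\Pi'$ on $G$
with the same marginals as $\Pi$ at $b$ and $s$ satisfies
\[ y_j^n\,\Pi'_{r_j}\le\omega_{r_j}\qquad\text{for all }j. \]
The set of attainable vectors is compact. It contains a positive vector, as we see
by applying Propositions~\ref{pr:BM} and~\ref{pr:flow} and surgery successively at
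the times $(r_{j-1},r_j,s)$, $j=1,\dots,k-1$. Choose an attainable vector which
dominates this one and has maximal sum.

The same propositions, applied at $(r_{j-1},r_j,r_{j+1})$, allow us to replace $y_j$
by $M^*_{r_{j-1},r_j,r_{j+1}}(y_{j-1}^n,y_{j+1}^n)^{1/n}$ without changing the other
entries. By maximality,
\[ y_{j-1}+y_{j+1}\le2\cos\big(\Delta\theta\sqrt{K/N}\big)^{N/n}y_j
=2\cos\big(\Delta\theta\sqrt{K_\Delta/n}\big)\,y_j. \]
Here the equality defines $K_\Delta$, and $\cos\sqrt{-x}$ means $\cosh\sqrt x$.
Taylor expansion shows $K_\Delta\to K$ as $\Delta\downarrow0$. The discrete Sturm
comparison theorem for this positive sequence gives
\[ K_\Delta(s-b)^2\theta^2<n\pi^2. \]
It also shows that the entry $y$ at the time $t$ is at least the right hand side of
\eqref{eq:ODE}, with $r=b$ and with $K_\Delta$ in place of $K$.

Suppose that $K>0$ and that two points are at distance greater than $\pi\sqrt{n/K}$.
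Take $\mu_0,\mu_1$ on small balls around them, so that we may choose
$\ell_->\pi\sqrt{n/K}$. For $b$ near $0$ and $s=T$ near $1$, Lemma~\ref{lm:TV}
provides a nonzero $\Pi$ on $G$ with bounded densities at $b$ and $s$. This
contradicts the last inequality, and the diameter bound follows.

In particular, $K(s-b)^2\theta^2<n\pi^2$ whenever $G\ne\emptyset$.
Since $\Pi'_t$ is carried by $Z(A,B)$, we have $\omega_t[Z(A,B)]\ge y^n\|\Pi\|$.
Letting $\Delta\downarrow0$ gives $\BM(M_{b,t,s})$.
\end{proof}

\section{Displacement convexity of $\varphi$-relative entropies}\label{sc:ent}

We return to the entropies of \cite{OT2}. In this section the curvature parameter
is zero, and $K$ denotes a modulus of convexity. For $\Psi\in C(X)$ and
$U\in\DC_N$ put
\[ H_U(\mu):=U_\omega(\mu)+\int_X\Psi\,d\mu. \]
Up to an additive constant, the $m$-relative entropy with $m=1-1/N$ is
$H_m=m^{-1}E_N+\int\Psi\,d\mu$. For measures concentrated on
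$\{\exp_\varphi(-\Psi)>0\}$, the $\varphi$-relative entropy is $H_U$ with
$U=h_\varphi$, again up to a constant. Moreover, $h_\varphi\in\DC_N$ whenever
$\theta_\varphi\le2-m$ \cite[Lemma~3.3 and Theorem~3.5]{OT2}.

We say that a functional $H$ is \emph{$K$-convex along} a geodesic $(\mu_t)$ if
\[ H(\mu_t)\le(1-t)H(\mu_0)+tH(\mu_1)-\frac K2(1-t)tW_2(\mu_0,\mu_1)^2,\qquad t\in(0,1). \]
We shall assume that $\Psi$ is $K$-convex along every minimal geodesic of $X$.
On a Riemannian manifold this is the condition $\mathrm{Hess}\,\Psi\ge K$ of
\cite{OT2}. On a branching space it is stronger than convexity along some geodesic
between each pair of points. Following Lott and Villani, we work with compactly
supported measures.

\begin{theorem}[Displacement convexity of families of entropies]\label{th:ent}
Let $(X,d,\omega)$ be as in Theorem~$\ref{th:main}$, $N\in(-\infty,0)\cup[2,\infty)$
and $m=1-1/N$. Let $\Psi\in C(X)$ be $K$-convex along every minimal geodesic.
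Then the following are equivalent.
\begin{enumerate}[{\rm(A)}]
\item $(X,d,\omega)$ satisfies $\CD(0,N)$.
\item Any two compactly supported probability measures are joined by a minimal
geodesic along which $H_m$ is $K$-convex.
\item Any two compactly supported probability measures are joined by a minimal
geodesic along which all the $H_U$, $U\in\DC_N$, are $K$-convex.
\end{enumerate}
The implication {\rm(B)} $\Rightarrow$ {\rm(A)} holds for every $\Psi\in C(X)$.
\end{theorem}

\begin{proof}
(C) $\Rightarrow$ (B) is clear.

(A) $\Rightarrow$ (C). Cover the two supports by finitely many disjoint Borel sets
$C_j$ of positive measure and of diameter at most $\delta$. For instance, take
Voronoi cells of a maximal separated set. Put
\[ \mu_i^\delta:=\sum_j\frac{\mu_i[C_j]}{\omega[C_j]}\,\omega|_{C_j}\in\cP_b(X). \]
Jensen's inequality gives $U_\omega(\mu_i^\delta)\le U_\omega(\mu_i)$ for all $U$.
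Join $\mu_0^\delta$ and $\mu_1^\delta$ by the plan given by Theorem~\ref{th:main},
and take a weak limit as $\delta\downarrow0$. By lower semi-continuity, all the
$U_\omega$ are convex along the limit. The potential energy is $K$-convex along
every optimal plan, so (C) follows.

(B) $\Rightarrow$ (A). We show that the proof of Theorem~\ref{th:main}, with
curvature parameter zero, goes through under (B). That proof used the curvature
condition only in Lemma~\ref{lm:TV} and in \eqref{eq:slab}. Lemma~\ref{lm:TV}
remains valid because $\int\Psi\,d\mu_t$ is continuous in $t$. It remains to show
\begin{equation}\label{eq:slab0}
\omega[F_{i,a}]\ge\|Q_{i,a}\|\,\mathsf m,\qquad\mathsf m:=\sM^p_{1/N}(u_\ve,v_\ve).
\end{equation}
As in the smooth case \cite{OT1}, we separate the two terms of $H_m$ by scaling
the densities. Below, $C$ depends only on $K$, $N$ and the bounds of $\Psi$ and $d$
on a fixed compact set.

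Let $N\ge2$, so that $m<1$. Normalize the measures $\mu',\mu''$ of Step~2 to
probability measures. Choose $\gamma\in G_i$ of level $a$ and put $o:=\gamma_1$.
Then $D_a(o)\ge(1-b)l_i$ exceeds all values of $D_a$ on the supports of $\mu'$ and
$\mu''$. By the argument following \eqref{eq:par}, every optimal plan from
$\kappa\mu'+(1-\kappa)\delta_o$ to $\kappa\mu''+(1-\kappa)\delta_o$ keeps the mass
at $o$ fixed and moves $\kappa\mu'$ optimally to $\kappa\mu''$. Apply (B) to these
measures. The contributions of $\delta_o$ cancel, and the estimates in the proof of
Lemma~\ref{lm:Jen} give
\[ -\kappa^mg_N\big(\omega[F_{i,a}]\big)\le-\kappa^mg_N\big(\|Q_{i,a}\|\,\mathsf m\big)+C\kappa. \]
Dividing by $\kappa^m$ and letting $\kappa\downarrow0$, we obtain \eqref{eq:slab0}.

Let $N<0$. For a.e.\ $a$, the law of $\sigma$ under $Q_{i,a}$ has no atoms, because
$Q\ll\Pi\otimes d\sigma$. Split $Q_{i,a}$ into pieces of equal small mass $\kappa$,
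according to disjoint intervals of values of $\sigma$. By \eqref{eq:par}, the
$p$-intermediate measures of different pieces lie in disjoint subsets $Z'$ of
$F_{i,a}$, distinguished by the values of $D_a$. Applying (B) to each normalized
piece gives
\[ \omega[Z']^{1/N}\le(\kappa\mathsf m)^{1/N}+C. \]
Since $N<0$, this yields $\omega[Z']\ge(1-o(1))\kappa\mathsf m$ as
$\kappa\downarrow0$, uniformly over the pieces. Summation proves \eqref{eq:slab0}.

Thus $\LV(0,N)$ holds, and in particular so does (A).
\end{proof}

\end{document}
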